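\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mat}{\mathbb{C}^{N\times N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Curvature estimates for lattice Yang--Mills fields with arbitrary boundary conditions in dimensions 3 and 4}
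\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider lattice Yang--Mills theory in three and four dimensions with a compact simply connected gauge group, such as $SU(N)$. We prove that, whatever the boundary condition, a plaquette variable at distance $R$ from the boundary differs from the identity by $O(R^{-2}+\beta^{-1/2})$, with Gaussian tails. Both terms are optimal. In particular all Gibbs states satisfy a large-field estimate and all ground states are flat. For every other choice of a nontrivial compact Lie group and a dimension $d\ge3$ we construct a ground state which is not flat, and the estimate fails. The proof rests on a discrete Caccioppoli inequality that needs no smallness assumption and on an integration by parts against the covariant Green's function.
\end{abstract}

\section{Introduction}

Let $G\ne\{1\}$ be a closed subgroup of $U(N)$ and let $d\ge3$. A gauge field $U$ assigns to each oriented edge $(x,y)$ of $\Z^d$ an element $U(x,y)=U(y,x)^{-1}$ of $G$. For a plaquette $p$ let $U_p$ be the product of these elements around $p$. The Hilbert--Schmidt norm $|U_p-1|$ measures the curvature of $U$ at $p$. For a finite set $\Lambda$ of edges the Wilson action \cite{Wil74} is $S_\Lambda(U)=\sum_p|U_p-1|^2$, where the sum is over the plaquettes that contain an edge of $\Lambda$. The Gibbs measure with inverse coupling $\beta>0$ and boundary condition $\tau$ is
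\[
\mu^\tau_{\Lambda,\beta}(\mathrm dU)=\frac1{Z^\tau_{\Lambda,\beta}}\exp(-\beta S_\Lambda(U))\prod_{e\in\Lambda}\ud U(e)\prod_{e\notin\Lambda}\delta_{\tau(e)}(\mathrm dU(e))\,,
\]
where $\mathrm dU(e)$ is the normalised Haar measure. A \emph{Gibbs state} is a probability measure on gauge fields which has these measures as its conditional distributions. We call $U$ a \emph{minimiser in $\Lambda$} if it minimises $S_\Lambda$ among the fields that agree with it outside $\Lambda$, and a \emph{ground state} if it is a minimiser in every finite $\Lambda$. We call $U$ \emph{flat} if $U_p=1$ for all $p$.

The analysis of this model at weak coupling, i.e.\ for large $\beta$, starts from the premise that $U_p$ is close to $1$. We ask whether this is true far from the boundary for \emph{every} boundary condition, or whether a boundary condition can hold a defect in the bulk. Uniformity in $\tau$ is what one needs for statements about all Gibbs states and for arguments that condition on the field outside a box. It is also part of the hypothesis in Chatterjee's criterion for confinement \cite{Cha21}. The difficulty is that the boundary of a box of side $R$ can force an action of order $R^{d-1}$, while a single plaquette with $|U_p-1|\approx1$ contributes only an amount of order one.

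At strong coupling the influence of the boundary is controlled by the cluster expansion of Osterwalder and Seiler \cite{OS78}. The weak-coupling estimates that we know of concern special boundary conditions. On a torus one can use reflection positivity and the chessboard estimate \cite{FILS78}, see e.g.\ Kov\'acs and Tomboulis \cite{KT98} and Faria da Veiga and O'Carroll \cite{FO22}. Balaban's ultraviolet stability bounds \cite{Bal85a,Bal89} are also set on a torus. For free boundary conditions Chatterjee \cite[Thm.~8.1]{Cha16} bounds the total action by $CR^d\beta^{-1}\log\beta$. Pointwise curvature estimates for classical solutions are known under smallness assumptions, see Uhlenbeck \cite{Uhl82} in the continuum and Balaban \cite{Bal85b} on the lattice.

The closest earlier work is that of Garban and de Montgolfier \cite{GM26}, who study the corresponding question for the spin $O(N)$ model, building on the interior energy bound of Hardt, Kinderlehrer and Lin \cite{HKL88}. For $d=2$ and $N\ge3$ they prove a H\"older estimate for minimisers that is uniform in the boundary condition. They deduce that a gradient exceeds $\delta$ with probability at most $\delta$ when $\beta$ and the size of the box are suitable powers of $1/\delta$. They also bound the energy of minimisers in all dimensions and construct a non-constant ground state for $d=N=2$. We are not aware of an earlier result of this type for gauge fields.

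Our main result gives the optimal estimate for gauge fields. Here and below, simply connected groups are understood to be connected.

\begin{theorem}\label{t:main}
Let $d=3$ or $d=4$ and let $G$ be simply connected. Then there are $c,C>0$, depending only on $G$ and $d$, with the following property. Let $\Lambda$ be a finite set of edges, let $p$ be a plaquette, and let $R_p$ be one plus the $\ell^\infty$-distance from $p$ to the nearest edge not in $\Lambda$. Then for all $\tau$, all $\beta>0$ and all $t\ge0$
\begin{equation}\label{e:main}
\mu^\tau_{\Lambda,\beta}\Big(|U_p-1|\ge \frac{C}{R_p^2}+t\Big)\le2\exp(-c\beta t^2)\,.
\end{equation}
\end{theorem}

Neither of the scales $R_p^{-2}$ and $\beta^{-1/2}$ can be improved, see Remark~\ref{r:optimal}. The assumptions on $d$ and $G$ are sharp as well.

\begin{theorem}\label{t:equiv}
Let $d\ge3$ and let $G\ne\{1\}$ be any closed subgroup of $U(N)$. The following statements are equivalent.
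\begin{itemize}
\item[i)] The estimate \eqref{e:main} holds with constants that depend only on $G$ and $d$.
\item[ii)] There is a constant $C$ such that every minimiser $U$ in every finite $\Lambda$ satisfies $|U_p-1|\le CR_p^{-2}$ for all $p$.
\item[iii)] Every ground state on $\Z^d$ is flat.
\item[iv)] $G$ is simply connected and $d\le4$.
\end{itemize}
\end{theorem}

Thus the classical vacuum of $SU(N)$ lattice gauge theory is unique up to gauge transformations in dimensions three and four, and in no higher dimension. At positive temperature we obtain a Peierls estimate without any assumption of translation invariance or reflection positivity.

\begin{corollary}\label{c:peierls}
Let $d=3$ or $d=4$, let $G$ be simply connected and let $\mu$ be any Gibbs state. Then $\mu(|U_p-1|>t)\le2\exp(-c\beta t^2)$ for all $p$ and all $t\ge0$. If $0<t\le1$ and $\beta t^2\ge C$, then for any distinct plaquettes $p_1,\dots,p_n$
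\[
\mu\big(|U_{p_i}-1|\ge t\text{ for all }i\big)\le\exp\big(-c\beta t^{2+d/2}n\big)\,.
\]
\end{corollary}

The first claim follows from \eqref{e:main} by letting $\Lambda$ grow. For the second, choose an integer $R$ of order $t^{-1/2}$ such that $CR^{-2}\le t/2$, with $C$ as in \eqref{e:main}. At least $cn/R^d$ of the plaquettes have a corner at the centre of pairwise disjoint cubes of side $2R$. Given the edges that are not interior to these cubes, the corresponding events are independent, and each has probability at most $2e^{-c\beta t^2/4}\le e^{-c\beta t^2/8}$. This proves the corollary. In particular, for fixed $t$ and large $\beta$ the plaquettes with $|U_p-1|\ge t$ do not percolate in any Gibbs state. We make no claim about uniqueness of the Gibbs state or decay of correlations.

\bigskip

The proof of Theorem~\ref{t:main} has two parts. The first is a bound for the action in a cube. We compare $U$ with a field that agrees with $U$ on the one-dimensional skeleton of a randomly shifted Whitney decomposition. Since $\pi_0(G)=\pi_1(G)=\pi_2(G)=0$, a cube of side $\ell$ can be filled in at a cost of at most $C\ell^{d-4}$, however rough $U$ is. This gives a Caccioppoli inequality. Averaging over shifted grids goes back to Federer and Fleming \cite{FF60}, and extension over cubical grids is used for connections by Petrache and Rivi\`ere \cite{PR17}. As in \cite{HKL88}, the vanishing of homotopy groups is what removes the dependence on the boundary data. For linear equations, discrete Caccioppoli inequalities and an iteration over scales were used to obtain mesh-independent estimates by Dolzmann \cite{Dol99} and by M\"uller and Schweiger \cite{MS19}.

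The second part passes from averages to a single plaquette. The curvature satisfies an elliptic equation whose right-hand side consists of a quadratic term and a derivative of the gradient of the action. Under the Gibbs measure this gradient acts as a noise of size $\beta^{-1/2}$. We estimate its effect by integration by parts, taking into account that the covariant Green's function itself depends on the field. The quadratic term is absorbed by a version for moments of Schoen's scaling argument \cite{Sch84}.

The non-flat ground states in Theorem~\ref{t:equiv} are lattice counterparts of vortices, of Dirac monopoles and of Yang's monopole in five dimensions \cite{Yan78}. A defect that is forced by a boundary condition might stay close to the boundary and disappear in the infinite-volume limit. We therefore force it by a weak penalisation on the whole lattice.

\bigskip

Section~\ref{s:prelim} fixes notation, and Section~\ref{s:equation} derives the equation for the curvature. In Section~\ref{s:extension} we construct the comparison fields, and in Section~\ref{s:action} we use them to bound the action. Section~\ref{s:noise} treats the noise term. The non-flat ground states are constructed in Section~\ref{s:defects}, which depends only on Section~\ref{s:prelim}. In Section~\ref{s:proofs} we prove Theorems~\ref{t:main} and~\ref{t:equiv}.

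\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

The constants $c,C$ depend only on $G\subset U(N)$ and $d$, and their values may differ between occurrences. Any further dependence is shown by a subscript.

On $\Mat$ we use the real scalar product $\langle A,B\rangle=\operatorname{Re}\tr(A^*B)$ and the associated norm, which is invariant under multiplication by unitary matrices on either side. Let $\g$ be the Lie algebra of $G$ and let $P_\g$ be the orthogonal projection onto $\g$. It commutes with conjugation by $G$, and $P_\g(A^*)=-P_\g A$. In particular $P_\g1=0$. Let $\Pi$ be the nearest-point projection onto $G$. It is well defined and Lipschitz on the $\varepsilon_G$-neighbourhood of $G$ for some $\varepsilon_G>0$. There it satisfies $\Pi(gAh)=g\Pi(A)h$ for $g,h\in G$ and $\Pi(A^*)=\Pi(A)^{-1}$.

We regard edges and plaquettes as closed subsets of $\R^d$. A field on a set $E\subset\R^d$ is a gauge field defined on the edges contained in $E$. The holonomy along a path is the ordered product of the edge variables. For a lattice square $P$ we write $U_P$ for the holonomy around $\partial P$. The number $|U_P-1|$ does not depend on the starting point or the orientation. It is also invariant under gauge transformations $U^g(x,y)=g(x)U(x,y)g(y)^{-1}$.

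Let $Q_r=[-r,r]^d$. The radii $r,s,R$ are always integers. An edge is \emph{free in $Q_r$} if it lies in $Q_r$ but not in $\partial Q_r$. We set
\[
S_r(U)=\sum_{p\subset Q_r}|U_p-1|^2\,,\qquad I_r(U)=\min\{S_r(V)\colon V=U\text{ on }\partial Q_r\}\,.
\]
Both quantities are gauge invariant. We write $\mu^\tau_{R,\beta}$ for the Gibbs measure on the free edges of $Q_R$. Its density is proportional to $e^{-\beta S_R}$. If we condition $\mu^\tau_{\Lambda,\beta}$ on the edges outside $\Lambda'\subset\Lambda$, we obtain a Gibbs measure on $\Lambda'$. We refer to this as the Markov property. Norms of random variables are denoted by $\|\cdot\|_{L^q}$ and norms of lattice functions by $\|\cdot\|_{\ell^q}$.

We use two classical facts, see \cite{Bot56}: if $G\neq\{1\}$ is compact and simply connected, then $\pi_2(G)=0$ and $\pi_3(G)\ne0$.

\subsection{Elementary inequalities}

For $g\in G$ and $A_1,\dots,A_4\in\g$ we have
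\begin{align}
|g-1-P_\g g|&\le C|g-1|^2\,,\label{e:proj}\\
\big|e^{A_1}e^{A_2}e^{A_3}e^{A_4}-1-(A_1+A_2+A_3+A_4)\big|&\le C\max_i|A_i|^2\,.\label{e:exp}
\end{align}
If $G$ is connected, every $g\in G$ can be written as $e^A$ with $A\in\g$ and $|A|\le C|g-1|$. The holonomy around a square $P$ is a product of conjugates of the holonomies of its plaquettes. Since $|gh-1|\le|g-1|+|h-1|$, this gives
\begin{equation}\label{e:stokes}
|U_P-1|\le\sum_{p\subset P}|U_p-1|\,.
\end{equation}

\begin{lemma}[Axial gauge]\label{l:axial}
Let $K=K'\times[0,\ell]$ be a lattice cube of dimension $k\ge1$ and side $\ell$. Let $E$ be either $K$ or $(K'\times\{0\})\cup(\partial K'\times[0,\ell])$. If $U$ is a field on $E$ with $|U_p-1|\le\kappa$ for all $p\subset E$, then there is a gauge transformation $g$ such that $|U^g(e)-1|\le k\ell\kappa$ for all $e\subset E$.
\end{lemma}

\begin{proof}
Choose $g$ on $K'\times\{0\}$ by induction on $k$, and extend it so that $U^g=1$ on all edges in the last direction. Then $U^g(e)$ changes by at most $\kappa$ when $e$ is moved by one step in that direction.
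\end{proof}

Let $\Delta w(x)=\sum_{y\sim x}(w(y)-w(x))$, and let $\Gamma$ be the decaying solution of $-\Delta\Gamma=\delta_0$ on $\Z^d$. By \cite[Thm.~4.3.1]{LL10},
\begin{equation}\label{e:green}
0<\Gamma(x)\le C(1+|x|)^{2-d}\,,\qquad|\Gamma(x+e_i)-\Gamma(x)|\le C(1+|x|)^{1-d}\,.
\end{equation}

\begin{lemma}[Mean value inequality]\label{l:mean}
Let $r\ge1$ and $\Omega=Q_r\cap\Z^d$. If $w,h\ge0$ and $-\Delta w\le h$ in $\Omega$, then
\[
w(0)\le\frac C{r^d}\sum_{x\in\Omega}w(x)+\sum_{x\in\Omega}\Gamma(x)h(x)\,.
\]
\end{lemma}

\begin{proof}
We may assume $r\ge8$. Let $0\le\zeta\le1$ be equal to $1$ for $|x|_\infty\le r/2$ and to $0$ outside $Q_{r-1}$, with first and second differences bounded by $C/r$ and $C/r^2$. By \eqref{e:green} the function $-\Delta(\zeta\Gamma)-\delta_0$ is bounded by $Cr^{-d}$, and it vanishes outside $\Omega$. Now multiply it by $w$ and sum by parts.
\end{proof}

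In Sections~\ref{s:equation}--\ref{s:noise} we assume that $d\in\{3,4\}$ and that $G$ is simply connected.

\section{The lattice Yang--Mills equation}\label{s:equation}

\subsection{An equation for the curvature}

We write $U_i(x)=U(x,x+e_i)$ and
\[
U_{ij}(x)=U_i(x)U_j(x+e_i)U_i(x+e_j)^{-1}U_j(x)^{-1}\,,\qquad F_{ij}=P_\g U_{ij}=-F_{ji}\,.
\]
The size of the curvature near $x$ is measured by
\[
f(x)=\sum_{i<j}|U_{ij}(x)-1|\,,\qquad\bar f(x)=\max_{|y-x|_\infty\le2}f(y)\,.
\]
For $\varphi\colon\Z^d\to\g$ let $T_i\varphi(x)=U_i(x)\varphi(x+e_i)U_i(x)^{-1}$. This is an orthogonal operator on $\ell^2$. We define
\[
\nabla_i=T_i-1\,,\qquad L=\sum_i\nabla_i^*\nabla_i=\sum_i(2-T_i-T_i^*)\,,\qquad J_j=\sum_i\nabla_i^*F_{ij}\,.
\]
Note that $\nabla_i^*=-T_i^*\nabla_i$, so that $\|\nabla_i^*\varphi\|_{\ell^2}=\|\nabla_i\varphi\|_{\ell^2}$.

Up to a factor, $J$ is the gradient of the action. More precisely, if the edge $(x,x+e_j)$ is free in $Q_R$ and we replace $U_j(x)$ by $e^{t\xi}U_j(x)$ with $\xi\in\g$, then
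\begin{equation}\label{e:force}
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}S_R=2\langle\xi,J_j(x)\rangle\,.
\end{equation}
To see this, observe that for each $i\ne j$ there are two plaquettes in the $(i,j)$-plane through this edge. If we traverse them starting with this edge, their holonomies $W$ satisfy $P_\g W=-F_{ij}(x)$ and $P_\g W=T_i^*F_{ij}(x)$, respectively. The derivative of $|e^{t\xi}W-1|^2$ at $t=0$ is $2\langle\xi,W\rangle$, and \eqref{e:force} follows.

\begin{lemma}\label{l:weitz}
For every field $U$ and all $x$, $i$, $j$ we have
\[
\big|LF_{ij}(x)-\nabla_iJ_j(x)+\nabla_jJ_i(x)\big|\le C\bar f(x)^2\,.
\]
\end{lemma}

\begin{proof}
Both sides are gauge invariant, and the left-hand side only involves edges in $x+Q_2$. By Lemma~\ref{l:axial} we can assume that $U_k=e^{A_k}$ with $|A_k|\le C\bar f(x)$ on these edges. Let $\partial_k$ be the ordinary forward difference. By \eqref{e:exp} we have $F_{kl}=\partial_kA_l-\partial_lA_k+O(\bar f(x)^2)$ on the plaquettes of $x+Q_2$. Since $|F_{kl}|\le\bar f(x)$ there, replacing $\nabla$ and $\nabla^*$ by $\partial$ and $\partial^*$ also causes an error $O(\bar f(x)^2)$. After these replacements the expression to be estimated is
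\[
\sum_k\partial_k^*\big(\partial_k(\partial_iA_j-\partial_jA_i)-\partial_i(\partial_kA_j-\partial_jA_k)+\partial_j(\partial_kA_i-\partial_iA_k)\big)\,,
\]
which is zero.
\end{proof}

\subsection{The covariant Green's operator}

The definition of $L$ shows that $2d|\varphi(x)|\le|L\varphi(x)|+\sum_{y\sim x}|\varphi(y)|$. This is Kato's inequality
\begin{equation}\label{e:kato}
-\Delta|\varphi|\le|L\varphi|\,.
\end{equation}
Let $\Omega=Q_r\cap\Z^d$. The operator $L$ is positive definite on finitely supported functions. Hence for every $v\colon\Z^d\to\g$ there is a unique function $\cG v$ that vanishes outside $\Omega$ and solves $L\cG v=v$ in $\Omega$. The operator $\cG$ is symmetric and depends smoothly on $U$.

\begin{lemma}\label{l:green}
For all $U$, $r$, $v$, $i$ and $j$ we have $|\cG v|\le\Gamma*|v|$ and
\[
\|\nabla_i\cG v\|_{\ell^2}\le C\|v\|_{\ell^1}\,,\qquad\|\nabla_i\cG\nabla_j^*v\|_{\ell^2}\le\|v\|_{\ell^2}\,.
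\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{e:kato} and the maximum principle. It implies $\sum_i\|\nabla_i\cG v\|_{\ell^2}^2=\langle\cG v,v\rangle\le C\|v\|_{\ell^1}^2$. Finally, $\varphi=\cG\nabla_j^*v$ satisfies $\sum_i\|\nabla_i\varphi\|_{\ell^2}^2=\langle\nabla_j\varphi,v\rangle$, which gives the last claim.
\end{proof}

\section{Extension of gauge fields}\label{s:extension}

The aim of this section is the following estimate. It holds for all fields, without any assumption on their curvature.

\begin{proposition}\label{p:compare}
For every field $U$ and all $0\le s<r$ we have
\begin{align}
I_r(U)&\le C\big(S_r(U)-S_s(U)\big)+C\frac{r^{d-1}}{(r-s)^3}\,,\label{e:compare1}\\
I_{2r}(U)&\le C\big(S_{2r}(U)-S_r(U)\big)\,.\label{e:compare2}
\end{align}
\end{proposition}

We first fill in a single cube and then apply the result to the cells of a Whitney decomposition.

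\subsection{Cubes}

\begin{lemma}\label{l:cube}
Let $k\in\{2,3,4\}$, let $K=[0,\ell]^k$ be a lattice cube, and let $0\le m\le M$. Let $V$ be a field on $\partial K$. If $k=2$ assume that $|V_K-1|\le m$, and if $k\ge3$ assume that $|V_p-1|\le m\ell^{-2}$ for all $p\subset\partial K$. Then $V$ extends to a field on $K$ with $|V_p-1|\le C_Mm\ell^{-2}$ for all $p\subset K$.
\end{lemma}

The topology of $G$ enters through the next lemma. It is a special case of known Lipschitz extension theorems \cite{LS05}, and we include the short proof.

\begin{lemma}\label{l:lip}
Let $j\in\{1,2,3\}$, $T=[0,\ell]^j$ and $0\le m\le M$. Every map $h\colon\partial T\cap\Z^j\to G$ with Lipschitz constant $m/\ell$ extends to a map $T\cap\Z^j\to G$ with Lipschitz constant $C_Mm/\ell$.
\end{lemma}

\begin{proof}
Extending each real coordinate separately we obtain $H\colon T\to\Mat$ with Lipschitz constant $Cm/\ell$. If $m$ is less than a small constant $m_0$, then $H(T)$ lies in the domain of $\Pi$ and we take $\Pi\circ H$. So let $m\ge m_0$. It is then enough to achieve the Lipschitz constant $C_M/\ell$. If $\ell\le C_M$, any extension does this. Otherwise $H(\partial T)$ lies in the domain of $\Pi$, and $\gamma(z)=\Pi(H(\ell z))$ is a $CM$-Lipschitz map $\partial[0,1]^j\to G$. It remains to extend $\gamma$ to a $C_M$-Lipschitz map $[0,1]^j\to G$.

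Fix a small $\varepsilon>0$. By the Arzel\`a--Ascoli theorem the $CM$-Lipschitz maps $\partial[0,1]^j\to G$ have a finite $\varepsilon$-net $\gamma_1,\dots,\gamma_n$ in the supremum norm. Since $\pi_{j-1}(G)=0$, each $\gamma_i$ has a continuous extension $[0,1]^j\to G$. Let $H_i\colon[0,1]^j\to\Mat$ be smooth and $\varepsilon$-close to this extension. For a suitable $i$ the map $\gamma-H_i$ on $\partial[0,1]^j$ is bounded by $2\varepsilon$ and $C_M$-Lipschitz. Extending and truncating each coordinate we get a $C_M$-Lipschitz extension $H'$ with $|H'|\le C\varepsilon$. Then $\Pi\circ(H_i+H')$ is the required map.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:cube}]$ $\\
\emph{Step 1: A good gauge on $\partial K$}\\
We claim that after a gauge transformation
\begin{equation}\label{e:goodgauge}
|V(e)-1|\le C_M\frac m\ell\quad\text{for all }e\subset\partial K\,.
\end{equation}
Let $T$ be the face $\{x_k=\ell\}$. By Lemma~\ref{l:axial} we can assume that $|V(e)-1|\le Cm/\ell$ on all other faces, and in particular on $\partial T$. The same lemma gives a gauge transformation $h$ on $T$ with $|V^h(e)-1|\le Cm/\ell$ for $e\subset T$.

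If $k=2$ we can take $\kappa=0$ in both applications. Then the values of $h$ at the two endpoints of $T$ have distance $|V_K-1|\le m$. If $k\ge3$, then for each edge $(x,y)$ in $\partial T$
\[
|h(x)-h(y)|\le|V^h(x,y)-1|+|V(x,y)-1|\le C\frac m\ell\,.
\]
In both cases the restriction of $h$ to $\partial T$ has Lipschitz constant $Cm/\ell$. Let $\tilde h$ be its extension from Lemma~\ref{l:lip}. The map $g=\tilde h^{-1}h$ equals $1$ on $\partial T$, and we extend it by $1$ to $\partial K$. Then $V^g=V$ on the other faces, while $V^g(x,y)=\tilde h(x)^{-1}V^h(x,y)\tilde h(y)$ on $T$. Thus $V^g$ satisfies \eqref{e:goodgauge}.

\emph{Step 2: Linear interpolation}\\
The statement of the lemma is gauge invariant, so we may assume \eqref{e:goodgauge}. Write $V(x,y)=e^{A(x,y)}$ with $A(y,x)=-A(x,y)$ and $|A|\le C_Mm/\ell$. Let $\curl A(p)$ be the sum of $A$ around $p$. By \eqref{e:exp} and $m\le M$ we have $|\curl A(p)|\le C_Mm\ell^{-2}$ for $p\subset\partial K$.

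We extend $A$ by transfinite interpolation, cf.\ \cite{GH73}. First set $A=0$ on the other edges of $K$, and set $A(x,x)=0$. Let $\sigma_{i,t}$ be the map that replaces the $i$-th coordinate by $t$, and define
\[
(E_iA)(x,y)=\Big(1-\frac{x_i}\ell\Big)A(\sigma_{i,0}x,\sigma_{i,0}y)+\frac{x_i}\ell A(\sigma_{i,\ell}x,\sigma_{i,\ell}y)\,.
\]
The operators $E_i$ preserve antisymmetry and commute. For any $B$ the function $(1-E_i)B$ vanishes on the faces $\{x_i=0\}$ and $\{x_i=\ell\}$. Therefore
\[
\tilde A=A-(1-E_1)\cdots(1-E_k)A
\]
agrees with $A$ on $\partial K$. Moreover $\tilde A(x,y)$ is a sum of boundedly many terms $\pm w(x)A(\sigma x,\sigma y)$, where $\sigma$ is the projection onto a proper face of $K$ and $w\colon K\to[0,1]$ has Lipschitz constant $C/\ell$. When we sum such a term around a plaquette $p$, we can replace $w$ by a constant at a cost of $C_Mm\ell^{-2}$. What remains is this constant times $\curl A(\sigma p)$ if $\sigma p$ is a plaquette, and zero otherwise. Hence $|\tilde A|\le C_Mm/\ell$ and $|\curl\tilde A|\le C_Mm\ell^{-2}$. By \eqref{e:exp} the field $e^{\tilde A}$ is the required extension.
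\end{proof}

\subsection{Whitney decompositions}

Fix $r\ge1$ and $a\in\Z^d$. A dyadic cube is a cube $a+\ell(z+[0,1]^d)$ with $z\in\Z^d$ and side $\ell\in\{1,2,4,\dots\}$. Let $\varrho(x)=(r-|x|_\infty)_+$. Call a dyadic cube $K\subset Q_r$ admissible if $\ell(K)=1$ or if $\varrho\ge8\ell(K)$ on $K$. The maximal admissible cubes form a tiling $\cW$ of $Q_r$. The parent of $K\in\cW$ contains a point with $\varrho<16\ell(K)$, and so
\begin{equation}\label{e:whitney}
\frac{\varrho(x)}{18}<\ell(K)\le\max\Big(1,\frac{\varrho(x)}8\Big)\quad\text{for }x\in K\in\cW\,.
\end{equation}
In particular the sides of two cubes of $\cW$ that touch differ by a factor of at most $2$.

For $x\in Q_r$ let $\ell(x)$ be the smallest side of a cube of $\cW$ containing $x$. The \emph{cell} of $x$ is the relatively open face, of any dimension, of the dyadic grid of mesh $\ell(x)$ that contains $x$.

If $y$ lies in the cell of $x$, then $\ell(y)=\ell(x)$. Indeed, $x$ and $y$ belong to the same dyadic cubes of side $\ell(x)$, so $\ell(y)\le\ell(x)$. Suppose that $y$ lies in a smaller cube of $\cW$. The ancestor of this cube of side $\ell(x)\ge2$ contains $x$, and it lies in $Q_r$ by \eqref{e:whitney}. It is therefore a union of smaller cubes of $\cW$, which contradicts the definition of $\ell(x)$.

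It follows that the cells partition $Q_r$, and that each cell has a well-defined side $\ell$ and is a face of a cube of $\cW$ with this side. Its relative boundary is a union of boundedly many cells of lower dimension and of side $\ell$ or $\ell/2$. Every edge in $\partial Q_r$ is the closure of a $1$-cell. In the rest of this section $P$ denotes the closure of a $2$-cell.

\begin{lemma}\label{l:skeleton}
Every field $V$ on the union of the closed $1$-cells extends to $Q_r$ in such a way that
\[
S_r(V)\le C\sum_P\ell(P)^{d-4}|V_P-1|^2\,.
\]
\end{lemma}

\begin{proof}
For a closed cell $K$ of dimension $k\ge2$ let $m(K)=\max_{P\subset K}|V_P-1|$. Note that $m(K)\le2\sqrt N$. We extend $V$ successively to the cells of dimension $k=2,\dots,d$ so that
\[
|V_p-1|\le C_k\,m(K)\,\ell(K)^{-2}\quad\text{for all }p\subset K\,.
\]
For $k=2$ this is Lemma~\ref{l:cube}. For $k\ge3$ each plaquette in $\partial K$ lies in a closed cell of lower dimension and of side at least $\ell(K)/2$ which is contained in $K$. Thus we can apply Lemma~\ref{l:cube} with $m=Cm(K)$ and $M=2C\sqrt N$. The extensions to different cells of the same dimension concern different edges.

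In the end each $K\in\cW$ contributes at most $C\ell(K)^{d-4}m(K)^2$ to the action. This implies the claim, because each $P$ lies in boundedly many $K\in\cW$, and their sides are comparable to $\ell(P)$.
\end{proof}

\begin{lemma}\label{l:shift}
For every field $U$ and all $0\le s<r$ there is $a\in\Z^d$ such that
\[
\sum_{P\cap Q_s=\emptyset}\ell(P)^{d-4}|U_P-1|^2\le2\big(S_r(U)-S_s(U)\big)\,.
\]
\end{lemma}

\begin{proof}
By \eqref{e:stokes} and the Cauchy--Schwarz inequality the term belonging to $P$ is at most $\ell(P)^{d-2}\sum_{p\subset P}|U_p-1|^2$. Choose $a$ uniformly in $\{0,\dots,2^r-1\}^d$. A given plaquette $p$ lies in at most one $P$, and \eqref{e:whitney} leaves at most two possible values $\ell$ for the side of $P$. For such a value to occur, the $d-2$ coordinates that are constant on $p$ must be congruent to those of $a$ modulo $\ell$. This has probability $\ell^{2-d}$. Hence the inequality holds in expectation.
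\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:compare}]$ $\\
\emph{Step 1: Proof of \eqref{e:compare1}}\\
Choose $a$ as in Lemma~\ref{l:shift} and apply Lemma~\ref{l:skeleton} to the restriction of $U$. The resulting field agrees with $U$ on $\partial Q_r$. It remains to estimate the contribution of those $P$ that meet $Q_s$. By \eqref{e:whitney} their sides exceed $(r-s)/18$. The cubes of $\cW$ of side $\ell$ lie in $Q_r\cap\{\varrho<18\ell\}$, so there are at most $C(r/\ell)^{d-1}$ of them. Since $|U_P-1|\le2\sqrt N$, the contribution is at most
\[
C\sum_{\ell=2^n>(r-s)/18}\Big(\frac r\ell\Big)^{d-1}\ell^{d-4}\le C\frac{r^{d-1}}{(r-s)^3}\,.
\]

\emph{Step 2: Proof of \eqref{e:compare2}}\\
We use the decomposition of $Q_{2r}$ and choose $a$ by Lemma~\ref{l:shift} for the radii $r<2r$. Let $\ell_0\le\max(1,r/4)$ be the largest side in $\cW$. Let $B$ be the smallest box with corners in $a+\ell_0\Z^d$ that contains $Q_r$ in its interior. Then $B\subset Q_{r+\ell_0}\subset Q_{2r}$, and both $\partial B$ and $\inte B$ are unions of cells. By \eqref{e:whitney} all cells in $B$ have side at least $r/24$, so their number is bounded.

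Choose a spanning tree in the graph formed by the $0$-cells and $1$-cells of $\partial B$. After a gauge transformation the holonomy of $U$ along each $1$-cell of the tree is $1$. The other $1$-cells and the $2$-cells of $\partial B$ are the generators and relators of a presentation of $\pi_1(\partial B)$. This group is trivial because $d\ge3$. So in the free group each generator is a product of conjugates of relators and their inverses. There are boundedly many generators and relators, and each relator has length at most $8$. Thus only finitely many presentations occur, and the number of factors is bounded. It follows that the holonomy along each $1$-cell in $\partial B$ has distance at most $C\Sigma$ from $1$, where
\[
\Sigma=\sum_{P\subset\partial B}|U_P-1|\,.
\]

Now let $V=1$ on the edges of all $1$-cells in $\inte B$, and let $V=U$ on the edges of the other $1$-cells. For the boundedly many $2$-cells in $\inte B$ we get $|V_P-1|\le C\Sigma$. Their total contribution in Lemma~\ref{l:skeleton} is at most
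\[
Cr^{d-4}\Sigma^2\le C\sum_{P\subset\partial B}\ell(P)^{d-4}|U_P-1|^2\,.
\]
For every other $2$-cell $P$ is disjoint from $\inte B$, and hence from $Q_r$, and $V_P=U_P$. Since $V=U$ on $\partial Q_{2r}$, Lemma~\ref{l:skeleton} and the choice of $a$ give \eqref{e:compare2}.
\end{proof}

\section{Estimates for the action}\label{s:action}

In this section and the next, $\beta\ge1$ and $U$ has the law $\mu^\tau_{R,\beta}$ with an arbitrary $\tau$.

\subsection{Caccioppoli inequalities}

We first show that $U$ is a quasi-minimiser up to a thermal error. To avoid a factor $\log\beta$ we need upper and lower bounds for the partition function with the same power of $\beta$. They come from a familiar count in the axial gauge (cf.\ \cite{Cha16,FO22}), which we carry out for fixed boundary values.

\begin{lemma}\label{l:quasi}
Let $1\le r\le R$ and $X_r=(S_r-4I_r)_+$. Then $\|X_r\|_{L^q}\le Cqr^d/\beta$ for all $q\ge1$.
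\end{lemma}

\begin{proof}
By the Markov property we may assume $r=R$, so that $I_r$ is deterministic. Let $V$ be a field that attains $I_r$. Let $Z(\beta)$ be the integral of $e^{-\beta S_r}$ over the free edges. Let $\mathcal T$ be the set of edges $(x-e_1,x)$ with $x\in\inte Q_r$. Any values on $\mathcal T$ can be turned into those of $V$ by a gauge transformation that equals $1$ on $\partial Q_r$. Hence $Z(\beta)$ is unchanged if we fix $U=V$ on $\mathcal T$ and integrate only over the remaining $n\le Cr^d$ free edges.

Let $\nu=\frac12\dim G$. If $|U(e)-V(e)|\le\beta^{-1/2}$ on these $n$ edges, then $S_r(U)\le2I_r+Cr^d/\beta$. Therefore
\[
Z(\beta)\ge(c\beta^{-\nu})^n\exp(-2\beta I_r-Cr^d)\,.
\]

For the upper bound we order the $n$ edges and assign a plaquette to each of them. First come the edges $e$ not parallel to $e_1$, by increasing first coordinate, and we assign to $e$ the plaquette between $e-e_1$ and $e$. The other edges are parallel to $e_1$ and end on the face $\{x_1=r\}$. We order them by increasing second coordinate and assign to $e$ the plaquette between $e-e_2$ and $e$. The plaquette assigned to $e$ contains no edge that comes later than $e$. We drop all other plaquettes from $S_r$ and integrate over the edges in reverse order. This gives
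\[
Z(\beta/2)\le\Big(\int_Ge^{-\beta|g-1|^2/2}\ud g\Big)^n\le(C\beta^{-\nu})^n\,.
\]
Thus $\E e^{\beta(S_r-4I_r)/2}=e^{-2\beta I_r}Z(\beta/2)/Z(\beta)\le e^{Cr^d}$. So $\beta X_r/2$ exceeds $Cr^d+t$ with probability at most $e^{-t}$, and the claim follows.
\end{proof}

We insert Proposition~\ref{p:compare} into $S_r\le4I_r+X_r$ and fill the hole, as in \cite{Wid71}. That is, we move the term with the smaller cube to the left-hand side and divide by its coefficient. We obtain a constant $\theta\in(0,1)$ such that
\begin{align}
S_s&\le\theta S_r+C\frac{r^{d-1}}{(r-s)^3}+X_r&&\text{for }0\le s<r\le R\,,\label{e:cacc1}\\
S_r&\le\theta S_{2r}+X_{2r}&&\text{for }1\le r\le R/2\,.\label{e:cacc2}
\end{align}
Since $S_r-S_{r-1}\le Cr^{d-1}$, the case $s=r-1$ of \eqref{e:compare1} also gives
\begin{equation}\label{e:crude}
S_r\le Cr^{d-1}+X_r\,.
\end{equation}

\subsection{Decay of the action}

For $q\ge1$ we set
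\[
u(R,q)=R^{-2}+\sqrt{q/\beta}\,.
\]

\begin{proposition}\label{p:action}
Let $1\le r\le R/2$ and $q\ge1$. Then
\begin{equation}\label{e:action1}
\|S_r\|_{L^q}\le C\big(r^{d-4}+qr^d/\beta\big)\,.
\end{equation}
Moreover, for every $\varepsilon>0$,
\begin{equation}\label{e:action2}
\|r^{-d}S_r\|_{L^q}^{1/2}\le\varepsilon r^{-2}+C_\varepsilon u(R,q)\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi(s)=\|S_s\|_{L^q}$. For \eqref{e:action1} we use a discrete form of the iteration lemma of Giaquinta and Giusti \cite{GG82}. Let
\[
A=\max_{0\le s\le2r}(2r-s)^3\Phi(s)\,,\qquad D=r^{d-1}+qr^{d+3}/\beta\,,
\]
and fix $\eta\in(0,1)$ with $\theta'=\theta(1-\eta)^{-3}<1$. If $\eta(2r-s)<1$, then \eqref{e:crude} and Lemma~\ref{l:quasi} give $(2r-s)^3\Phi(s)\le\eta^{-3}\Phi(2r)\le CD$. Otherwise let $s'=s+\lfloor\eta(2r-s)\rfloor$. Then
\[
s'-s\ge\frac\eta2(2r-s)\quad\text{and}\quad2r-s'\ge(1-\eta)(2r-s)\,.
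\]
Hence \eqref{e:cacc1} for the radii $s<s'$ and Lemma~\ref{l:quasi} imply $(2r-s)^3\Phi(s)\le\theta'A+CD$. Taking the maximum over $s$ we find $A\le CD$, and the choice $s=r$ yields \eqref{e:action1}.

Now let $k\ge1$. If $2^{k+1}r\le R$, we apply \eqref{e:cacc2} $k$ times and then use \eqref{e:action1} at the radius $2^kr$. Because $d\le4$, this gives
\[
r^{-d}\Phi(r)\le C\theta^kr^{-4}+C_k\,q/\beta\,.
\]
If $2^{k+1}r>R$, then \eqref{e:action1} gives $r^{-d}\Phi(r)\le C_kR^{-4}+Cq/\beta$. We obtain \eqref{e:action2} by choosing $k$ such that $C\theta^k\le\varepsilon^2$.
\end{proof}

\section{The thermal part of the curvature}\label{s:noise}

For a minimiser $J$ vanishes on the free edges. Under the Gibbs measure we have the following substitute. Its proof is modelled on moment estimates for the divergence operator in Malliavin calculus, cf.\ \cite{Nua06}.

\begin{proposition}\label{p:noise}
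Let $q\ge2$ be an even integer, and suppose that $1\le r\le R/8$ and $qr^4\le\beta$. Let $\cG$ be the covariant Green's operator of $\Omega=Q_r\cap\Z^d$. Then for all $x\in\Omega$ and $i\ne j$
\[
\|(\cG\nabla_iJ_j)(x)\|_{L^q}\le C\sqrt{q/\beta}\,.
\]
\end{proposition}

\begin{proof}
Fix a unit vector $\xi\in\g$ and set $\psi=\cG(\xi\delta_x)$ and $\varphi=\nabla_i^*\psi$. It suffices to estimate
\[
Z=\langle\xi,(\cG\nabla_iJ_j)(x)\rangle=\langle\varphi,J_j\rangle\,.
\]
The function $\varphi$ is supported in $Q_{r+1}$. By Lemma~\ref{l:green} and \eqref{e:green} we have, for every $U$,
\begin{equation}\label{e:psi}
\|\psi\|_{\ell^\infty}+\|\nabla_j\psi\|_{\ell^2}+\|\varphi\|_{\ell^2}\le C\,,\qquad\|\psi\|_{\ell^1}\le Cr^2\,.
\end{equation}

\emph{Step 1: Dependence of $\varphi$ on the field}\\
Let $\alpha\colon\Z^d\to\g$ be supported in $Q_{r+1}$. Denote by $D_\alpha$ the derivative at $t=0$ under the variation $U_j(y)\mapsto e^{t\alpha(y)}U_j(y)$, which only changes free edges of $Q_R$. The operators $T_k$ with $k\ne j$ are not affected, while $D_\alpha T_j=\ad_\alpha T_j$ and $D_\alpha T_j^*=-T_j^*\ad_\alpha$. Thus $D_\alpha L=\nabla_j^*\ad_\alpha-\ad_\alpha\nabla_j$. Differentiating the equation for $\psi$ we find
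\[
D_\alpha\psi=-\cG\nabla_j^*[\alpha,\psi]+\cG[\alpha,\nabla_j\psi]\,.
\]
Since $i\neq j$, we have $D_\alpha\varphi=\nabla_i^*D_\alpha\psi$, and Lemma~\ref{l:green} gives
\begin{equation}\label{e:dphi}
\|D_\alpha\varphi\|_{\ell^2}\le\|[\alpha,\psi]\|_{\ell^2}+C\|[\alpha,\nabla_j\psi]\|_{\ell^1}\,.
\end{equation}
By \eqref{e:psi} the right-hand side is at most $C\|\alpha\|_{\ell^2}$. We also have $\|D_\alpha J_j\|_{\ell^2}\le C\|\alpha\|_{\ell^2}$, because $J_j(y)$ is a fixed smooth function of boundedly many edges near $y$. Finally, the sum of $|J_j|^2$ over $Q_{r+1}$ is at most $CS_{r+2}$. Together these bounds show that
\begin{equation}\label{e:dZ}
|D_\alpha Z|\le|\langle D_\alpha\varphi,J_j\rangle|+|\langle\varphi,D_\alpha J_j\rangle|\le C(1+S_{r+2})\|\alpha\|_{\ell^2}\,.
\end{equation}

\emph{Step 2: Integration by parts}\\
Let $(\alpha_n)$ be the family of functions $\xi'\delta_y$, where $y\in Q_{r+1}\cap\Z^d$ and $\xi'$ runs through an orthonormal basis of $\g$. By the invariance of the Haar measure and \eqref{e:force}, every smooth function $H$ of the field satisfies
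\[
2\beta\,\E\big[H\langle\alpha_n,J_j\rangle\big]=\E[D_{\alpha_n}H]\,.
\]
We take $H=\langle\alpha_n,\varphi\rangle Z^{q-1}$ and sum over $n$. This yields
\begin{equation}\label{e:ibp}
2\beta\,\E Z^q=\E\big[bZ^{q-1}\big]+(q-1)\E\big[Z^{q-2}D_\varphi Z\big]\,,\qquad b=\sum_n\langle\alpha_n,D_{\alpha_n}\varphi\rangle\,.
\end{equation}
Here $D_\varphi Z$ is the linear map $\alpha\mapsto D_\alpha Z$ evaluated at $\alpha=\varphi$.

By \eqref{e:dphi} the term of $b$ belonging to $\xi'\delta_y$ is at most $C(|\psi(y)|+|\psi(y+e_j)|)$ in absolute value. Hence $|b|\le Cr^2$ by \eqref{e:psi}. Since $r+2\le R/2$ and $qr^4\le\beta$, the estimate \eqref{e:action1} gives $\|S_{r+2}\|_{L^q}\le C$. Thus $\|D_\varphi Z\|_{L^q}\le C$ by \eqref{e:dZ} and \eqref{e:psi}. Applying H\"older's inequality in \eqref{e:ibp} we arrive at
\[
\beta\|Z\|_{L^q}^2\le Cr^2\|Z\|_{L^q}+Cq\,.
\]
Therefore $\|Z\|_{L^q}\le Cr^2/\beta+C\sqrt{q/\beta}$. This proves the claim because $r^2\le\sqrt\beta$.
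\end{proof}

\section{Non-flat ground states}\label{s:defects}

In this section $G$ is an arbitrary closed subgroup of $U(N)$.

\begin{proposition}\label{p:defect}
Let $k\ge2$, and suppose that there is a continuous map $\gamma\colon\mathbb S^{k-2}\to G$ which has no continuous extension to the closed unit ball of $\R^{k-1}$. Then for every $d\ge k$ there is a ground state on $\Z^d$ that is not flat.
\end{proposition}

We first define a reference field on $\Z^k$ that has $\gamma$ as its clutching function. For $z=(z',z_k)\in\R^k$ let $\hat\gamma(z)=\gamma(z'/|z'|)$ if $z'\ne0$, and $\hat\gamma(z)=1$ otherwise. For $x\in\Z^k$ let $n(x)=1$ if $x_k\ge1$, and $n(x)=0$ otherwise. Set
\[
a^0_{xy}(z)=\hat\gamma(z)^{n(y)-n(x)}\,,
\]
and let $U^0(x,y)=a^0_{xy}(x)$ for neighbours $x,y$. Since $\gamma$ is uniformly continuous, $|U^0_p-1|\to0$ as $p\to\infty$.

The next lemma says that a field which is asymptotic to $U^0$ has a defect somewhere. That lattice fields of small curvature determine a principal bundle is due to L\"uscher \cite{Lus82}. We give a direct argument by iterated averaging, in the manner of Grove, Karcher and Ruh \cite{GKR74}.

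\begin{lemma}\label{l:obstruction}
There is $\delta>0$ such that every field $U$ on $\Z^k$ with $|U(e)-U^0(e)|\to0$ as $e\to\infty$ has a plaquette with $|U_p-1|>\delta$.
\end{lemma}

\begin{proof}
Suppose that $|U_p-1|\le\delta$ for all $p$, where $\delta$ is small. Let $O_x=x+(-1,1)^k$, and let $\chi_x(z)=\prod_i(1-|z_i-x_i|)_+$ be the corresponding partition of unity. The set $\mathcal V(z)=\{x\in\Z^k\colon z\in O_x\}$ consists of vertices of a single unit cube. Consider families $a$ of continuous maps $a_{xy}=a_{yx}^{-1}\colon O_x\cap O_y\to G$. The \emph{error} of such a family is the supremum of $|a_{xw}(z)a_{wy}(z)-a_{xy}(z)|$ over all $z$ and all $x,y,w\in\mathcal V(z)$. We call the family a cocycle if its error is zero.

\emph{Step 1: An approximate cocycle}\\
For $|x-y|_\infty\le1$ let $W_{xy}=W_{yx}^{-1}$ be the holonomy of $U$ along a fixed shortest path from $x$ to $y$. By Lemma~\ref{l:axial}, applied to unit cubes, this family of constant maps has error at most $C\delta$. By assumption there is $\rho\ge2$ such that $|W_{xy}-a^0_{xy}(z)|\le\delta$ whenever $|z|\ge\rho$ and $x,y\in\mathcal V(z)$. In this region $a^0_{xy}$ is continuous, since $n(x)\ne n(y)$ forces $0<z_k<1$ and hence $z'\ne0$. Let $\zeta\colon\R^k\to[0,1]$ be continuous, equal to $0$ for $|z|\le\rho$ and equal to $1$ for $|z|\ge2\rho$. Then
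\[
a_{xy}=\Pi\big((1-\zeta)W_{xy}+\zeta a^0_{xy}\big)
\]
has error at most $C\delta$ and agrees with $a^0_{xy}$ for $|z|\ge2\rho$.

\emph{Step 2: Correction to a cocycle}\\
Given a family $a$ with small error $\kappa$, define a new family by
\[
a'_{xy}(z)=\Pi\Big(\sum_{w\in\mathcal V(z)}\chi_w(z)a_{xw}(z)a_{wy}(z)\Big)\,.
\]
It is continuous and satisfies $a'_{yx}=(a'_{xy})^{-1}$ and $|a'_{xy}-a_{xy}|\le C\kappa$. It agrees with $a$ at every point $z$ at which $a$ satisfies the cocycle identities.

We claim that the error of $a'$ is at most $C\kappa^2$. Fix $z$ and $v\in\mathcal V(z)$. By the equivariance of $\Pi$ we may replace $a_{xy}(z)$ by $a_{vx}(z)a_{xy}(z)a_{yv}(z)$. Then $a_{xy}(z)=e^{\alpha_{xy}}$ with $\alpha_{xy}=-\alpha_{yx}\in\g$ and $|\alpha_{xy}|\le C\kappa$. With $b_x=\sum_w\chi_w(z)\alpha_{xw}$ the argument of $\Pi$ is $1+b_x-b_y+O(\kappa^2)$. Hence $a'_{xy}(z)=e^{b_x}e^{-b_y}+O(\kappa^2)$, which proves the claim.

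If $\delta$ is small enough, the iterates of $a\mapsto a'$, starting from the family in Step~1, therefore converge uniformly to a continuous cocycle $(g_{xy})$. It agrees with $a^0$ for $|z|\ge2\rho$.

\emph{Step 3: Contradiction}\\
Every principal $G$-bundle over $\R^k$ is trivial. So there are continuous maps $s_x\colon O_x\to G$ with $g_{xy}=s_x^{-1}s_y$. For $|z|\ge2\rho$ we have $s_x=s_y$ whenever $n(x)=n(y)$. In this region the $s_x$ thus define continuous maps $s_-$ on $\{z_k<1\}$ and $s_+$ on $\{z_k>0\}$, and $s_-^{-1}s_+=\hat\gamma$ where both are defined. Consider a large sphere centred at $\frac12e_k$. The map $s_+$ is defined on its closed upper hemisphere and $s_-$ on its closed lower hemisphere. Hence the restrictions of both maps to the equator extend to a ball. Then so does $\gamma$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:defect}]
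It suffices to consider $d=k$. Indeed, we can place a copy of a ground state on $\Z^k$ on each slice $\Z^k\times\{y\}$ and put $1$ on all other edges of $\Z^d$. The plaquettes that are not contained in a slice then have action zero, and no finite modification lowers the action in a slice.

For $m>0$ consider the penalised action $H_m=\sum_ph_p$ on $\Z^k$, where
\[
h_p(U)=|U_p-1|^2-|U^0_p-1|^2+m\sum_{e\subset p}|U(e)-U^0(e)|\,.
\]
We have
\[
|U_p-1|^2-|U_p^0-1|^2\ge-2|U^0_p-1|\,|U_p-U_p^0|\ge-2|U_p^0-1|\sum_{e\subset p}|U(e)-U^0(e)|\,.
\]
Outside a finite set of plaquettes, which depends only on $m$, we have $|U^0_p-1|\le m/4$ and thus
\[
h_p(U)\ge\frac m2\sum_{e\subset p}|U(e)-U^0(e)|\ge0\,.
\]
So $H_m$ is a lower semicontinuous function, with values in $(-\infty,\infty]$, on the compact space of all fields. Let $U^m$ minimise it. Since $H_m(U^m)\le H_m(U^0)=0$, the differences $|U^m(e)-U^0(e)|$ are summable. By Lemma~\ref{l:obstruction} there is a plaquette with $|U^m_p-1|>\delta$.

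Translate $U^m$ so that this plaquette contains the origin. Along a sequence $m\to0$ the translates converge on each edge to a field $U$, which is not flat. By the minimality of $U^m$, no modification of its translate on a finite set $\Lambda$ lowers $S_\Lambda$ by more than $Cm|\Lambda|$. Letting $m\to0$ we see that $U$ is a minimiser in $\Lambda$.
\end{proof}

\section{Proof of the main theorems}\label{s:proofs}

\subsection{Moment estimates}

Theorem~\ref{t:main} will follow from the next proposition.

\begin{proposition}\label{p:moments}
Let $d\in\{3,4\}$ and let $G$ be simply connected. Then for all $R\ge1$, all $\beta>0$, all $\tau$ and all even $q\ge2$
\[
\|f(0)\|_{L^q(\mu^\tau_{R,\beta})}\le C\big(R^{-2}+\sqrt{q/\beta}\big)\,.
\]
\end{proposition}

\begin{proof}
Since $f$ is bounded, we may assume $\beta\ge1$. Fix $\beta$ and an integer $R_0$. Let $K$ be the smallest constant such that
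\[
\|f(0)\|_{L^q(\mu^\tau_{R,\beta})}\le Ku(R,q)
\]
for all $1\le R\le R_0$, all $\tau$ and all even $q\ge2$. Clearly $K\le CR_0^2<\infty$. We have to bound $K$ independently of $R_0$ and $\beta$, and we may assume $K\ge64$. Fix $R\le R_0$, $\tau$ and $q$, and write $u=u(R,q)$ and $\lambda=Ku$.

\emph{Step 1: An estimate at scale $r$}\\
Suppose that $r\ge1$ and $r^2u\le\frac1{64}$. Then $r\le R/8$ and $qr^4\le\beta$. Let $\Omega=Q_r\cap\Z^d$, let $\cG$ be its covariant Green's operator, and set
\[
Y_{ij}=\cG(\nabla_iJ_j-\nabla_jJ_i)\,,\qquad Y=\sum_{i<j}|Y_{ij}|\,,\qquad w=\sum_{i<j}|F_{ij}-Y_{ij}|\,.
\]
By Lemma~\ref{l:weitz} and \eqref{e:kato} we have $-\Delta w\le C\bar f^2$ in $\Omega$. Moreover $w\le f+Y$, and $f\le w+Y+Cf^2$ by \eqref{e:proj}. Thus Lemma~\ref{l:mean} and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:pointwise}
f(0)\le C\big(r^{-d}S_{r+1}\big)^{1/2}+Y(0)+\frac C{r^d}\sum_{x\in\Omega}Y(x)+C\sum_{x\in\Omega}\Gamma(x)\bar f(x)^2\,.
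\end{equation}

We take the $L^q$-norm. The first term on the right is controlled by \eqref{e:action2}. The next two have norm at most $Cu$ by Proposition~\ref{p:noise}. For the last term let $R'=\lfloor R/2\rfloor$, and note that $x+Q_{R'}\subset Q_R$ for every lattice point $x\in Q_{r+2}$. The definition of $K$ allows arbitrary boundary conditions, so the Markov property implies
\[
\|f(x)\|_{L^{2q}}\le Ku(R',2q)\le9\lambda\,.
\]
Hence $\|\bar f(x)^2\|_{L^q}\le C\lambda^2$ for $x\in\Omega$. Since $\sum_{x\in\Omega}\Gamma(x)\le Cr^2$, we conclude from \eqref{e:pointwise} that for every $\varepsilon>0$
\begin{equation}\label{e:boot1}
\|f(0)\|_{L^q}\le C_*\big(\varepsilon r^{-2}+r^2\lambda^2\big)+C_\varepsilon u\,.
\end{equation}
Here $C_*\ge1$ does not depend on $\varepsilon$, and neither constant depends on $K$. After enlarging the constants we also have, without any condition on $u$,
\begin{equation}\label{e:boot2}
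\|f(0)\|_{L^q}\le C_*\varepsilon+C_\varepsilon u\,.
\end{equation}
For $R\ge2$ this is \eqref{e:action2} with $r=1$, and for $R=1$ it is trivial.

\emph{Step 2: Choice of the scale}\\
Let $\eta=1/(4C_*)$ and $\varepsilon=\eta/(16C_*)$. We claim that
\begin{equation}\label{e:boot3}
\|f(0)\|_{L^q}\le\frac\lambda2+C_\varepsilon u\,.
\end{equation}
If $\lambda>\eta$, this follows from \eqref{e:boot2}. If $\lambda\le\eta$, let $r=\lfloor\sqrt{\eta/\lambda}\rfloor\ge1$. Then $\eta/(4\lambda)\le r^2\le\eta/\lambda$, and in particular $r^2u\le\eta/K\le\frac1{64}$. So \eqref{e:boot1} applies, and its first term is at most $C_*(4\varepsilon/\eta+\eta)\lambda=\lambda/2$.

Since $R$, $\tau$ and $q$ were arbitrary, \eqref{e:boot3} means that $K\le K/2+C_\varepsilon$. Thus $K\le2C_\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $R_p=1$, the claim holds as soon as $C>2\sqrt N$. Otherwise let $R=R_p-1$, and translate so that the corner of $p$ with the smallest coordinates is the origin. Then $|U_p-1|\le f(0)$, and all free edges of $Q_R$ belong to $\Lambda$. Proposition~\ref{p:moments}, the Markov property and Markov's inequality give a constant $C_0$ such that for all even $q\ge2$
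\[
\mu^\tau_{\Lambda,\beta}\big(|U_p-1|\ge C_0R_p^{-2}+C_0\sqrt{q/\beta}\big)\le e^{-q}\,.
\]
Let $v=\beta t^2/C_0^2$. If $v\ge2$, we choose an even $q$ with $v/2\le q\le v$ and obtain the bound $e^{-v/2}$ in \eqref{e:main}. If $v<2$, then $2e^{-v/4}>1$. So \eqref{e:main} holds with $c=1/(4C_0^2)$.
\end{proof}

\subsection{Minimisers and ground states}

\begin{proof}[Proof of Theorem~\ref{t:equiv}]
That iv) implies i) is Theorem~\ref{t:main}.

Assume i), and let $c,C$ be the constants in \eqref{e:main}. Suppose that $V$ is a minimiser in $\Lambda$ with $|V_p-1|>CR_p^{-2}+t$ for some $p$ and some $t>0$. Among the fields that agree with $V$ outside $\Lambda$, those with
\[
|U_p-1|>CR_p^{-2}+t\quad\text{and}\quad S_\Lambda(U)<S_\Lambda(V)+ct^2/2
\]
form a neighbourhood of $V$, of Haar measure $\kappa>0$. Since $Z^V_{\Lambda,\beta}\le e^{-\beta S_\Lambda(V)}$, this neighbourhood has probability at least $\kappa e^{-c\beta t^2/2}$ under $\mu^V_{\Lambda,\beta}$. For large $\beta$ this contradicts \eqref{e:main}, so ii) holds.

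Statement iii) follows from ii) by letting $\Lambda$ grow.

Finally suppose that iv) fails. We apply Proposition~\ref{p:defect} with $k=2$ if $G$ is not connected, and with $k=3$ if $G$ is connected and $\pi_1(G)\ne0$. In the remaining case $G$ is simply connected and $d\ge5$. Then $\pi_3(G)\ne0$ and we take $k=5$. In each case iii) fails.
\end{proof}

\begin{remark}\label{r:optimal}
Both scales in Theorem~\ref{t:main} are optimal.

First let $\beta\ge1$ and suppose that $p$ contains an edge $e\in\Lambda$. Given the other edges, $U(e)$ has a density proportional to $e^{-\beta h}$ with $\|h\|_{C^2(G)}\le C$. Taylor expansion at a minimum of $h$ shows that this density is at most $C\beta^{\dim G/2}$. Hence $|U_p-1|\le t$ has probability at most $C(t\sqrt\beta)^{\dim G}$. So for every boundary condition $|U_p-1|\ge c\beta^{-1/2}$ with probability at least $\frac12$.

Next fix $g\in G\setminus\{1\}$, and let $V$ be a two-dimensional minimiser in $[-R,R]^2$ whose boundary values have holonomy $g$. By Lemma~\ref{l:cube} its action is at most $CR^{-2}$. For large $R$ it follows from \eqref{e:proj} that $|V_p-1|$ is comparable to $|F_{12}|$ on every plaquette of the square. In two dimensions the equation $J=0$ implies that $|F_{12}|$ is constant. So \eqref{e:stokes} gives $|V_p-1|\ge c|g-1|R^{-2}$ for \emph{all} plaquettes of the square. Placing copies of $V$ on parallel slices, as in the proof of Proposition~\ref{p:defect}, we obtain a minimiser in $Q_R$ whose curvature at the centre is of order $R^{-2}$. By the proof that i) implies ii), the term $CR_p^{-2}$ in \eqref{e:main} cannot be replaced by $o(R_p^{-2})$.
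\end{remark}

\end{document}
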